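\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{conjecture}{Conjecture}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\cI}{\mathcal{I}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\hook}{\mathbin{\lrcorner}}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ab}{ab}

\title{Rational integral curves of Pfaffian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We extend bend and break, the cone theorem and rational chain connectedness
to holomorphic Pfaffian systems on smooth complex projective varieties,
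with no integrability hypothesis.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Unless another ground field is named, we work over $\mathbb{C}$, and $M$ is a
smooth connected projective variety of dimension $n$. We show that positivity
forces a Pfaffian system on $M$ to have rational solutions, whether or not the
system is integrable. Here is a sample.

\begin{theorem}\label{theorem:Fano}
Suppose that $\cV \subset TM$ is a holomorphic vector subbundle and that
$\det \cV$ is ample. Then any two points of $M$ are joined by a chain of
rational curves tangent to $\cV$, on each of which $\det\cV$ has degree at most
$n+1$. In particular, $\cV$ is bracket generating at every point and $M$ is
rationally connected.
\end{theorem}

For $\cV=TM$, this is the theorem on Fano manifolds of Campana
\cite{Campana:1992} and Koll\'ar, Miyaoka and Mori \cite{KMM}.

\section{The main theorems}
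\subsection{Definitions used in the statements}

\subsubsection{Pfaffian systems and their canonical bundles}
\begin{definition}
A \emph{Pfaffian system} on $M$ is a vector bundle $\cI$, of rank $s<n$, with a
morphism $\iota \colon \cI \to T^*M$ which is injective on the general fiber.
Its \emph{singular locus} $Z$ is the set of points at which $\iota$ is not
injective. Its \emph{plane field} is the bundle $\cV=\cI^{\perp}$ on
$M\setminus Z$, of rank $r=n-s$. Its \emph{canonical bundle} is
\[
\kappa_{\cI}=\kappa_M \otimes \det \cI^*,
\]
where $\kappa_M$ is the canonical bundle of $M$. If $Z$ is empty, the system is
\emph{nonsingular}, and then $\kappa_{\cI}=\det \cV^*$.
\end{definition}

\begin{definition}
The system is \emph{integrable} if $\cV$ is closed under brackets. It is
\emph{bracket generating} at a point $x \notin Z$ if the local sections of $\cV$
and their iterated brackets span $T_xM$.
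\end{definition}

\subsubsection{Integral curves}
The letter $C$ always denotes a smooth connected projective curve, of genus $g$.
For a map $f \colon C \to M$ and a line bundle $L$ on $M$, let
$L \cdot f=\deg f^*L$.

\begin{definition}
A map $f \colon C \to M$ is \emph{integral} if $f^*\alpha=0$, as a 1-form on $C$,
for every local section $\alpha$ of $\cI$. An irreducible curve in $M$ is an
\emph{integral curve} if its normalization is an integral map.
\end{definition}

A curve which is not contained in $Z$ is integral just when it is tangent to
$\cV$.

\subsubsection{Negative rays}
\begin{definition}
Let $\cN$ be the closed convex cone spanned by the numerical classes of the
curves in $M$, and $\cN_Z$ the closed subcone spanned by the curves in $Z$. A
\emph{negative ray} is an extremal ray of $\cN$, not contained in $\cN_Z$, on
which $\kappa_{\cI}$ is negative.
\end{definition}

\subsection{The statements}

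\begin{theorem}\label{theorem:Main}
Suppose that
\begin{enumerate}
\item $\cI$ is a Pfaffian system on $M$ and
\item $H$ is an ample line bundle on $M$ and
\item $f \colon C \to M$ is a map whose image is not contained in $Z$ and
\item $\kappa_{\cI} \cdot f<0$.
\end{enumerate}
Then every point of $f(C)$ lies on a rational integral curve $R$ with
\[
H \cdot R \le (n+1) \, \frac{H \cdot f}{-\kappa_{\cI} \cdot f}.
\]
\end{theorem}

The map $f$ is not assumed to be integral, so the hypotheses do not supply any
algebraic solution of the system to start from.

\begin{theorem}\label{theorem:Psef}
Suppose that $\cV \subset TM$ is a nonzero saturated coherent subsheaf. Then at
least one of the following holds:
\begin{enumerate}
\item the general point of $M$ lies on a rational curve tangent to $\cV$, or
\item for every $m \ge 1$, every torsion-free quotient of $(\cV^*)^{\otimes m}$
has pseudoeffective determinant. In particular $\det \cV^*$ is pseudoeffective.
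\end{enumerate}
\end{theorem}

\begin{theorem}\label{theorem:Cone}
Every negative ray of a Pfaffian system $\cI$ is spanned by a rational integral
curve $R$ with
\[
-\kappa_{\cI} \cdot R \le r+1,
\]
and with $-\kappa_{\cI}\cdot R \le r$ if $\cI$ is not integrable. For $H$ ample
and $\varepsilon>0$, the class $\kappa_{\cI}+\varepsilon H$ is negative on only
finitely many negative rays. Hence there are countably many rational integral
curves $R_i$ so that
\[
\cN=\cN_{\kappa_{\cI} \ge 0}+\cN_Z+\sum_i \mathbb{R}_{\ge 0}[R_i].
\]
\end{theorem}

Both bounds are attained: the first by $\cV=T\PP^n$, and the second by the
contact structure on $\PP^{n}$ for $n \geq 3$ odd.

\begin{theorem}\label{theorem:Chains}
Suppose that
\begin{enumerate}
\item $\cI$ is a Pfaffian system on $M$ and
\item $f \colon C \to M \setminus Z$ is a map with $f^*\cV$ ample and
\item $\cI$ is bracket generating at some point of $f(C)$.
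\end{enumerate}
Then any two points of $M$ are joined by a chain of rational integral curves.
\end{theorem}

\begin{remark}
For $\cV=TM$, theorem~\ref{theorem:Main} is due to Mori \cite{Mori:1979} and
Miyaoka and Mori \cite{MiyaokaMori}, with the constant $n+1$ due to Jovanovic,
Lehmann and Riedl \cite{JLR}. Theorem~\ref{theorem:Cone} is then Mori's cone
theorem \cite{Mori:1982}. For foliations, the counterparts of
theorems~\ref{theorem:Main} and~\ref{theorem:Chains} are due to Miyaoka
\cite{Miyaoka}, Shepherd-Barron \cite{SB}, and Bogomolov and McQuillan
\cite{BM,KST}, and that of theorem~\ref{theorem:Psef} to Campana and P\u{a}un
\cite{CP}. See Spicer \cite{Spicer} for a foliated cone theorem. These arguments
use either the leaves or the quotient by the foliation in positive
characteristic, and a nonintegrable system has neither.

For nonintegrable systems, McKay \cite{McKay} used the theorems of Demailly
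\cite{Demailly:2002} and of Boucksom, Demailly, P\u{a}un and Peternell
\cite{BDPP} to find rational curves in $M$, and deduced rigidity of the Cartan
geometries associated to several such systems. That method does not make the
curves tangent to the system. On contact manifolds, rational curves of low degree
are automatically integral. They are the basis of the classification of
projective contact manifolds \cite{KPSW,OpenAI,HLW}. Araujo, Corr\^ea and
Massarenti \cite{ACM} classify systems with $s=1$ and $\kappa_{\cI}^*$ ample of
high index. We know of no earlier existence theorem for rational integral curves
of general nonintegrable systems.
\end{remark}

\begin{remark}
The proofs rest on three observations in characteristic $p$. First, any map
becomes integral when composed with the Frobenius morphism, because its
differential becomes zero. Second, $\kappa_{\cI}$ bounds the dimension of the
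space of integral maps from below, with an error which is a fraction $O(1/p)$ of
the degree. Third, a component of a limit of integral maps need not have an
integral curve as its image, but it does if it has degree less than $p$, counted
with multiplicity. So we break off a great many pieces at once, and keep the
smallest.
\end{remark}

\section{Deformations of integral maps}\label{section:Deformations}

In sections~\ref{section:Deformations} to~\ref{section:Breaking}, the ground field
is any algebraically closed field, of characteristic $p \ge 0$. Fix a Pfaffian
system $\cI$, a very ample line bundle $H$, and an integer $a>0$ so that $\cI$ and
$\cI^*$ are both subbundles of sums of copies of $H^{\otimes a}$. Let
$\vartheta \colon TM \to \cI^*$ be the transpose of $\iota$. The vanishing of
$f^*\cI \to \kappa_C$ defines a closed subscheme
\[
\Int(C,M) \subset \Hom(C,M),
\]
whose points are the integral maps.

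\begin{definition}
Suppose that $f \colon C \to M$ is integral. Define
$\delta \colon f^*TM \to f^*\cI^* \otimes \kappa_C$ by
\[
\langle \alpha, \delta \sigma\rangle
= d\left(\alpha(\sigma)\right)+f^*\left(\sigma \hook d\alpha\right),
\]
for local sections $\sigma$ of $f^*TM$ and $\alpha$ of $\cI$. The right hand side
is $\cO_M$-linear in $\alpha$, because $f^*\alpha=0$. For a function $u$ on $C$,
we have $\delta(u\sigma)=u \, \delta\sigma+\vartheta(\sigma) \otimes du$. So for
any local section $\lambda$ of $f^*\cI$, the expression
\[
\langle \delta^*\lambda,\sigma\rangle
=\langle \lambda,\delta\sigma\rangle-d\langle\lambda,\vartheta(\sigma)\rangle
\]
is $\cO_C$-linear in $\sigma$, and defines a local section $\delta^*\lambda$ of
$f^*T^*M \otimes \kappa_C$. A global section $\lambda$ of $f^*\cI$ is
\emph{abnormal} if $\delta^*\lambda=0$. Let $\ab(f)$ be the dimension of the space
of abnormal sections.
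\end{definition}

\begin{remark}
Over the real numbers, these are the variational equation and the abnormal
multipliers of the calculus of variations; see Hsu \cite{Hsu}.
\end{remark}

\begin{lemma}\label{lemma:Dimension}
The Zariski tangent space of $\Int(C,M)$ at $f$ is the kernel of $\delta$ on
$H^0(C,f^*TM)$. Every irreducible component of $\Int(C,M)$ through $f$ has
dimension at least
\[
-\kappa_{\cI} \cdot f+(n+s)(1-g)-\ab(f).
\]
\end{lemma}
\begin{proof}
Let $\HH^i$ be the hypercohomology of the two term complex $\delta$, placed in
degrees $0$ and $1$. Both terms are coherent, so any affine cover of $C$ computes
it.

Take a surjection $B' \to B$ of local Artin algebras whose kernel $J$ is killed by
the maximal ideal, and an integral deformation of $f$ over $B$. Since $M$ is
smooth, the deformation lifts to a map $f_i$ over $B'$ on each open set of an
affine cover. The differences $\sigma_{ij}=f_i-f_j$ are sections of
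$f^*TM \otimes J$. The maps $\alpha \mapsto f_i^*\alpha$ are sections $\beta_i$ of
$f^*\cI^* \otimes \kappa_C \otimes J$. If we change a lift by $\sigma$, the pullback
of a form $u \, dv$ changes by $\sigma(u) \, dv+u \, d(\sigma(v))$. Therefore
$\beta_i-\beta_j=\delta\sigma_{ij}$. So $(\sigma_{ij},\beta_i)$ is a cocycle. Its
class in $\HH^1 \otimes J$ is independent of the lifts and functorial in the
extension. It vanishes just when the lifts can be chosen to glue and to be
integral.

The same calculation shows that the tangent space is $\HH^0$. As usual for an
obstruction theory (see \cite[I.2]{Kollar}), the completed local ring at $f$ is
the quotient of a power series ring in $\dim \HH^0$ variables by at most
$\dim \HH^1$ equations. By Riemann--Roch,
\begin{align*}
\dim \HH^0-\dim \HH^1+\dim \HH^2
&=\chi(f^*TM)-\chi(f^*\cI^* \otimes \kappa_C) \\
&=-\kappa_{\cI} \cdot f+(n+s)(1-g).
\end{align*}

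It remains to see that $\dim\HH^2=\ab(f)$. The space $\HH^2$ is the cokernel of
$H^1(\delta)$. By Serre duality, its dual consists of those
$\lambda \in H^0(f^*\cI)$ for which $\langle\lambda,\delta\sigma\rangle$ vanishes in
$H^1(\kappa_C)$ for every $\sigma \in H^1(f^*TM)$. Exact differentials have no
residues, so $d \colon H^1(\cO_C) \to H^1(\kappa_C)$ is zero. Hence
$\langle\lambda,\delta\sigma\rangle=\langle\delta^*\lambda,\sigma\rangle$ in
$H^1(\kappa_C)$. By Serre duality again, this vanishes for all $\sigma$ just when
$\delta^*\lambda=0$.
\end{proof}

\begin{lemma}\label{lemma:Abnormal}
Suppose that $f$ is integral and that $f(b) \notin Z$ for some $b \in C$. If
$p=0$, then no nonzero abnormal section vanishes at $b$, so $\ab(f) \le s$. If
$p>0$, then
\[
\ab(f) \le s\left(1+\frac{a}{p} \, H \cdot f\right).
\]
\end{lemma}
\begin{proof}
Write a nonzero abnormal section as $\lambda=z^j\mu$, where $z$ is a local
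parameter at $b$ and $\mu(b) \ne 0$. Then
\[
0=\delta^*\lambda=z^j \, \delta^*\mu-j z^{j-1} \, \iota(\mu) \otimes dz.
\]
Since $\iota(\mu)$ does not vanish at $b$, the integer $j$ is zero in the ground
field. By our choice of $a$, we have $j \le a \, H \cdot f$. Filter the abnormal
sections by their order of vanishing at $b$. Each order contributes at most $s$
dimensions.
\end{proof}

\begin{corollary}\label{corollary:Dimension}
Suppose that $p>0$, and that $f$ is an integral map whose image is not contained
in $Z$. Then
\[
\dim_f \Int(C,M) \ge -\kappa_{\cI} \cdot f-\frac{as}{p} \, H \cdot f-(n+s)g.
\]
\end{corollary}

\section{Limits of integral maps}\label{section:Limits}

Take a smooth curve $T$, a point $0 \in T$, and an algebraic family of integral
maps $h_t \colon C \to M$, for $t \ne 0$. Blow up points of $C \times T$ above
$t=0$ until we obtain a surface $S$ and a morphism $F \colon S \to M$. The fiber
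of $S$ over $0$ is a divisor $\sum m_E E$. It consists of a copy of $C$, with
multiplicity one, and trees of smooth rational curves. Degrees are conserved:
\begin{equation}\label{equation:Degrees}
H \cdot h_t=\sum_E m_E \, (F^*H \cdot E).
\end{equation}

\begin{lemma}\label{lemma:Limit}
If $m_E$ is not zero in the ground field, then $F|_E$ is an integral map. If
$F|_E$ is not constant, and either $p=0$ or $m_E \, (F^*H \cdot E)<p$, then $F(E)$
is an integral curve.
\end{lemma}
\begin{proof}
Let $t$ also denote a local parameter at $0$. For any local section $\alpha$ of
$\cI$, the form $F^*\alpha \wedge dt$ vanishes where $t \ne 0$, and so everywhere.
Near a general point of $E$, write $t=u^m w$, where $u$ is an equation of $E$,
$m=m_E$ and $w$ is a unit. Dividing by $u^{m-1}$,
\[
F^*\alpha \wedge (mw \, du+u \, dw)=0.
\]
If $m \ne 0$ in the ground field, then $F^*\alpha \wedge du$ vanishes along $E$,
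i.e. $F^*\alpha$ pulls back to zero on $E$. Under the hypotheses of the second
statement, both $m$ and the degree of $E \to F(E)$ are nonzero in the ground
field. So $F|_E$ is integral and is separable onto its image, and the image is an
integral curve.
\end{proof}

Taking $C=\PP^1$ gives the following.

\begin{corollary}\label{corollary:Closed}
In characteristic zero, any limit in the Chow variety of rational integral curves
is a connected cycle whose components are rational integral curves. For each $e$,
the union of the rational integral curves of $H$-degree at most $e$ is closed.
\end{corollary}

\section{Breaking}\label{section:Breaking}

The next proposition breaks a curve at many points simultaneously, an idea which
we take from \cite{JLR}. We need to do so relative to a rational map.

\begin{proposition}\label{proposition:Break}
Suppose that $p>0$ and that
\begin{enumerate}
\item $\psi \colon M \dashrightarrow \PP^N$ is given by sections $s_0,\dots,s_N$
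of a line bundle $A$, with common zero locus $\Delta$, and
\item $h \colon C \to M$ is an integral map and
\item $b_1,\dots,b_k \in C$ are distinct points, with $h(b_i) \notin \Delta$, and
\item $H \cdot h<pk$.
\end{enumerate}
Let $W \subset \Int(C,M)$ be the set of maps which agree with $h$ at every $b_i$.
Let $W_0 \subset W$ be the closed set of those $h'$ with
$\psi \circ h'=\psi \circ h$. Suppose finally that
\[
\dim_h W-\dim_h W_0 \ge k+g.
\]
Then some point $h(b_i)$ lies on a connected union $\Gamma$ of rational integral
curves, of total $H$-degree at most $(H \cdot h)/k$, so that either $\Gamma$ meets
$\Delta$ or $\psi$ is not constant on $\Gamma$.
\end{proposition}
\begin{proof}
Let $L=h^*A$. The condition $h'^*A \cong L$ is given locally by $g$ equations. So
it holds on an irreducible subvariety $W' \subset W$ through $h$ of dimension at
least $\dim_h W-g$. Consider the morphism
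\[
W' \to \PP\left(H^0(C,L)^{\oplus(N+1)}\right), \qquad
h' \mapsto \left[h'^*s_0 : \dots : h'^*s_N\right].
\]
Its fiber through $h$ lies in $W_0$, so the closure of its image has dimension at
least $k$. For each tuple in this closure, the value at $b_i$ lies on the line
$\psi(h(b_i))$. So vanishing at $b_i$ is a single linear condition. Therefore the
closure contains a nonzero tuple $\tau_0$ which vanishes at all of
$b_1,\dots,b_k$.

Choose a family $h_t$ in $W'$, as in section~\ref{section:Limits}, whose tuples
$\tau_t$, suitably scaled, tend to $\tau_0$. Form $F \colon S \to M$. Let
$S_i \subset S$ be the preimage of $(b_i,0) \in C \times T$; it is a point or a tree
of rational curves. The strict transform of $\{b_i\} \times T$ meets $S_i$, so
$h(b_i) \in F(S_i)$.

Suppose that $F(S_i)$ misses $\Delta$ and that $\psi$ is constant on $F(S_i)$. Then
$(b_i,0)$ has a neighborhood $U \subset C \times T$ over which $F$ avoids $\Delta$
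and $\psi \circ F$ maps to an affine open set. As $U$ is normal, $\psi \circ F$
descends to a morphism on $U$. After shrinking $U$, the tuple $\tau_t(c)$ is
therefore a regular function $v(c,t)$ times a nowhere zero tuple. The function $v$
vanishes at $(b_i,0)$, and so on a curve through that point. This curve is not
$t=0$, because $\tau_0 \ne 0$. So $v$ vanishes at some $(c,t) \in U$ with
$t \ne 0$. There $h_t(c) \in \Delta$, a contradiction.

So each $F(S_i)$ either meets $\Delta$ or is not contracted by $\psi$. In
particular, it is not a point. The $k$ trees $S_i$ are disjoint. By
equation~\eqref{equation:Degrees}, one of them satisfies
\[
\sum_{E \subset S_i} m_E \, (F^*H \cdot E) \le \frac{H \cdot h}{k}<p.
\]
By lemma~\ref{lemma:Limit}, its image $\Gamma$ is a union of rational integral
curves.
\end{proof}

\begin{remark}
We will always estimate $\dim_h W \ge \dim_h \Int(C,M)-nk$.
\end{remark}

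\section{Reduction to positive characteristic}

We return to the complex numbers. Any finite collection of varieties, bundles,
maps and points is defined over a finitely generated ring
$\Lambda \subset \mathbb{C}$. A \emph{reduction} of the collection is its geometric
fiber over a closed point of $\operatorname{Spec} \Lambda$. After inverting an
element of $\Lambda$, any finite list of constructible properties of the collection
holds in every reduction, and every reduction has characteristic $p$ as large as we
please. In particular, the integer $a$ does not depend on the reduction.

The residue field at a closed point is a finite field $\mathbb{F}_q$. The reduction
of $C$ has its $q$-th power Frobenius endomorphism $\Phi$. Given
$f \colon C \to M$, we let
\[
f_m=f \circ \Phi^m, \qquad m \ge 1.
\]
Then $L \cdot f_m=q^m \, L \cdot f$ for every line bundle $L$. The differential of
$f_m$ is zero, so \emph{$f_m$ is integral}.

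We now prove theorem~\ref{theorem:Main}.
\begin{proof}
We can assume that $H$ is very ample. Let $d=-\kappa_{\cI} \cdot f$ and
$e=H \cdot f$, and let $e_0$ be the integer part of $(n+1)e/d$. Let
$d_p=d-ase/p$. Arrange that in every reduction $f(C) \not\subset Z$, $d_p>0$ and
\[
\frac{(n+1)e}{d_p}<e_0+1 \le p.
\]

Work in one reduction. By corollary~\ref{corollary:Dimension}, $\Int(C,M)$ has
dimension at least $q^m d_p-(n+s)g$ at $f_m$. Let
\[
k=\left\lfloor \frac{q^m d_p-(n+s+1)g}{n+1} \right\rfloor,
\]
and take $m$ so large that $k>0$ and $q^m e/k<e_0+1$. Apply
proposition~\ref{proposition:Break} to $h=f_m$ and any $k$ points $b_i$, with $\psi$
the embedding given by $H$. Here $W_0=\{h\}$ and $\dim_h W \ge k+g$. We find a
rational integral curve of degree at most $e_0$ through one of the points
$f(\Phi^m b_i)$. We can choose the points $\Phi^m b_i$ outside any given finite
set. So there is such a curve through $f(c)$ for infinitely many $c \in C$.

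Over $\Lambda$, the integral maps $\PP^1 \to M$ of degree between $1$ and $e_0$ form
a scheme of finite type. The points $c$ for which one of them takes $0$ to $f(c)$
form a constructible subset of the model of $C$ over $\Lambda$. This subset is dense
in every closed fiber, so it contains a dense open set. Therefore, over
$\mathbb{C}$, a nonconstant integral map of degree at most $e_0$ passes through
$f(c)$ for general $c$. Its image is a rational integral curve. By
corollary~\ref{corollary:Closed}, there is such a curve for every $c$.
\end{proof}

\section{Pseudoeffective canonical bundles}

\begin{theorem}[Boucksom, Demailly, P\u{a}un and Peternell \cite{BDPP}]%
\label{theorem:BDPP}
A line bundle on $M$ is pseudoeffective if and only if it has nonnegative degree on
every family of generically irreducible curves which covers $M$.
\end{theorem}

We now prove theorem~\ref{theorem:Psef}.
\begin{proof}
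Suppose first that $\det \cV^*$ is not pseudoeffective. Let
$\cV^{\perp} \subset T^*M$ be the annihilator of $\cV$. Choose a birational morphism
$\mu \colon M' \to M$, with $M'$ smooth and projective, so that the quotient $\cI'$
of $\mu^*\cV^{\perp}$ by its torsion is locally free. Pullback of forms makes $\cI'$
a Pfaffian system on $M'$. Away from a subset of codimension two in $M$, $\mu$ is an
isomorphism and $\cV$ is a subbundle. So the divisor class $\kappa_{\cI'}$ pushes
forward to $\det \cV^*$, and is not pseudoeffective. By theorem~\ref{theorem:BDPP},
the general point of $M'$ lies on a curve on which $\kappa_{\cI'}$ is negative. By
theorem~\ref{theorem:Main}, it lies on a rational integral curve. So (1) holds.

Now suppose that (1) fails. By the previous paragraph, applied to saturated
subsheaves of $\cV$, every subsheaf of $\cV$ has nonpositive degree on the class of
every covering family of curves. The maximal slope with respect to such a class is
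additive under reflexive tensor products \cite{GKP}. So every subsheaf of the
reflexive hull of $\cV^{\otimes m}$ also has nonpositive degree. Dualize and apply
theorem~\ref{theorem:BDPP} to obtain (2).
\end{proof}

\section{Extremal rays}

The following lemma is due to Kebekus \cite{Kebekus}. We include a proof, since our
families need not cover $M$ or be components of the space of all rational curves.

\begin{lemma}[Kebekus]\label{lemma:Kebekus}
Suppose that $U \to B$ is a $\PP^1$-bundle over an irreducible projective variety,
that $\nu \colon U \to M$ maps each fiber birationally onto a curve, and that each
curve arises from only finitely many fibers. Let $x$ be a general point of $\nu(U)$.
Then the tangent directions of the fibers define a finite morphism
$\nu^{-1}(x) \to \PP(T_xM)$.
\end{lemma}
\begin{proof}
Take a curve in $U$ contracted by $\nu$, and pull back the bundle to a smooth
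projective curve covering it. We get a ruled surface with a contracted section
$\gamma$. The surface has two dimensional image in $M$, so $\gamma^2<0$. Any other
section $\gamma'$ has $(\gamma'-\gamma)^2=0$, so
$\gamma'^2=2 \, \gamma' \cdot \gamma-\gamma^2>0$. Two disjoint sections have opposite
self-intersections, so one of them must be $\gamma$.

Call a point of $U$ a \emph{cusp} if the derivative of $\nu$ along the fiber vanishes
there. Suppose that the cusps map onto $\nu(U)$. Choose an irreducible closed set
$B_1$ of cusps which is generically finite onto $\nu(U)$. It is finite over $B$. The
pullback $U_1 \to B_1$ has a section $c$ of cusps. On a fiber, take an affine
coordinate $z$ with $c=\infty$, and write $\nu$ in a projective embedding as
$v_ez^e+v_{e-1}z^{e-1}+\dots$, with vector coefficients and $v_e \ne 0$. The cusp
condition says that $v_{e-1}=-e z_0 v_e$ for some number $z_0$. The point $z=z_0$ is
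independent of the choice of $z$, and defines a section $c'$ disjoint from $c$. The
fiber of $U_1$ over a general point of $\nu(U)$ is a curve, and meets $c$ and $c'$ in
finite sets. Pulling back to a component of this curve contradicts the previous
paragraph.

So $\nu^{-1}(x)$ contains no cusps, and the tangent direction is a morphism on it. If
this morphism were constant on a curve, the normal bundle of the corresponding
section $\gamma$ would be trivial, contradicting $\gamma^2<0$.
\end{proof}

\begin{lemma}\label{lemma:Length}
Suppose that a negative ray contains the class of a rational integral curve. Let $R$
be such a curve of least degree, and let $d=-\kappa_{\cI} \cdot R$. Then $d \le r+1$.
If $d=r+1$, then $\cI$ is integrable.
\end{lemma}
\begin{proof}
Let $W$ be an irreducible component of $\Int(\PP^1,M)$ through the normalization of
$R$. By minimality, every $f \in W$ is birational onto its image. No image lies in
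$Z$, because the ray is not in $\cN_Z$. Let $B$ be the normalization of the closure of
the image of $W$ in the Chow variety. By corollary~\ref{corollary:Closed}, the cycles
in $B$ are sums of rational integral curves. Their classes lie in the ray, since it is
extremal. By minimality, every cycle in $B$ is irreducible and reduced. The normalized
universal family $U \to B$ is then a $\PP^1$-bundle \cite[II.2]{Kollar}, and
$\dim U=\dim W-2$.

Let $x$ be a general point of $\nu(U)$; then $x \notin Z$. By
lemma~\ref{lemma:Kebekus}, $\nu^{-1}(x)$ maps finitely to $\PP(\cV_x)$. By
lemma~\ref{lemma:Dimension}, for every $f \in W$,
\[
r-1 \ge \dim \nu^{-1}(x) \ge d-2+\left(s-\ab(f)\right)+\left(n-\dim \nu(U)\right).
\]
By lemma~\ref{lemma:Abnormal}, $\ab(f) \le s$. So $d \le r+1$.

Suppose that $d=r+1$. Then $\nu(U)=M$, the general direction in $\cV_x$ is tangent to
some $f \in W$ with $f(0)=x$, and $\ab(f)=s$. By lemma~\ref{lemma:Abnormal}, the
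abnormal sections $\lambda$ span $f^*\cI$ near $0$. For a local section $\sigma$ of
$f^*\cV$, we have
$\langle\lambda,\delta\sigma\rangle=\langle\delta^*\lambda,\sigma\rangle=0$. So
$\delta\sigma=0$, which says that $d\alpha(\sigma,f')=0$ for every local section
$\alpha$ of $\cI$. Hence $d\alpha$ vanishes on $\cV_x$ for general $x$, and $\cI$ is
integrable.
\end{proof}

We now prove theorem~\ref{theorem:Cone}.
\begin{proof}
Take a negative ray, spanned by a class $\zeta$. Suppose first that it is exposed,
i.e. that it is the zero set in $\cN$ of a nef real class $D$. Fix an ample $H$ and a
number $c>0$ with $(H+c \, \kappa_{\cI}) \cdot \zeta<0$. The class $D$ is positive on
$\cN_Z \setminus \{0\}$. So for large $t$, the class $tD+H+c \, \kappa_{\cI}$ is
positive on $\cN_Z \setminus \{0\}$ and negative on $\zeta$. It is therefore negative
on some irreducible curve, which is not contained in $Z$. Apply
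theorem~\ref{theorem:Main} to that curve, with a rational ample class slightly larger
than $tD+H$. We find a rational integral curve $R_t$ with
\[
t \, D \cdot R_t+H \cdot R_t \le (n+1)c.
\]
The curves $R_t$ have bounded degree, so lie in finitely many numerical classes. Hence
$D \cdot R_t=0$ for large $t$, and $R_t$ spans the ray. Lemma~\ref{lemma:Length} now
gives a curve $R$ in the ray with the required bounds.

If $\kappa_{\cI}+\varepsilon H$ is negative on this ray, then
$H \cdot R<(r+1)/\varepsilon$. So it is negative on only finitely many exposed negative
rays. By Straszewicz's theorem, every extremal ray is a limit of exposed rays.
Therefore every negative ray is exposed. The decomposition follows, since $\cN$ is the
sum of its extremal rays.
\end{proof}

\section{Chains of rational integral curves}

Fix a very ample $H$ and an integer $e$. Say that two points of $M$ are
\emph{$e$-equivalent} if they are equal or are joined by a chain of rational integral
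curves, each of $H$-degree at most $e$. By corollary~\ref{corollary:Closed}, this
relation is generated by a proper family of connected cycles. So the following theorem
applies to it.

\begin{theorem}[Campana \cite{Campana:1981}; see {\cite[IV.4.16]{Kollar}}]
For the equivalence relation generated by a proper family of connected cycles on $M$,
there are a dense open set $M^0 \subset M$ and a proper surjective morphism
$\pi \colon M^0 \to Y$, each of whose fibers is an entire equivalence class.
\end{theorem}

We can take $Y$ to be affine and embed it in some $\PP^N$. Then $\pi$ defines a rational
map $\psi$, given by sections of a line bundle $A$ whose common zero locus $\Delta$
misses $M^0$. If $Y$ is a point, then $M^0=M$ and any two points are $e$-equivalent.

\begin{lemma}\label{lemma:Trap}
We can arrange that, in every reduction, the following holds. If a connected union
$\Gamma$ of rational integral curves, each of degree at most $e$, meets $M^0$, then
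$\Gamma$ misses $\Delta$ and $\psi$ is constant on $\Gamma$.
\end{lemma}
\begin{proof}
Consider the integral maps $u \colon \PP^1 \to M$ of degree at most $e$ with
$u(0) \in M^0$ and with $u(\infty)$ outside the fiber of $\pi$ through $u(0)$. They form
a scheme of finite type over $\Lambda$. Its generic fiber is empty, so after inverting
an element of $\Lambda$ it is empty. Then $\Gamma$ lies in one fiber of $\pi$.
\end{proof}

In each of the next two proofs, we assume that $\dim Y>0$, and use
proposition~\ref{proposition:Break} to contradict lemma~\ref{lemma:Trap}.

\subsection{Ample determinant}
We now prove theorem~\ref{theorem:Fano}. The device of minimizing the degree over a
fixed curve in $Y$ comes from \cite{KMM}.

\begin{proof}
Let $\cI=\cV^{\perp}$. Take $H=(\det \cV)^{\otimes j}$ very ample, and $e=j(n+1)$.
Suppose that $\dim Y>0$. Choose a map $f \colon C \to M$ which meets $M^0$, with
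$\psi \circ f$ not constant. Pass to a reduction in which this remains true, and in
which $\eta=1/j-as/p$ is positive and satisfies
\[
\frac{n+1}{\eta}<j(n+2)<p.
\]
Among the integral maps $h \colon C \to M$ which meet $M^0$ and have
$\psi \circ h=\psi \circ f_m$, choose one whose degree $e_m=H \cdot h$ is least. The
degree of $\psi \circ h$ is at least $q^m$ and at most $A \cdot h$, which is at most a
fixed multiple of $e_m$. So $e_m \to \infty$ as $m \to \infty$. Let
\[
k=\left\lfloor \frac{\eta \, e_m-(n+s+1)g}{n+1} \right\rfloor,
\]
and take $m$ so large that $k>0$ and $e_m/k<j(n+2)$. Choose $k$ points $b_i$ with
$h(b_i) \in M^0$. In the notation of proposition~\ref{proposition:Break},
corollary~\ref{corollary:Dimension} gives $\dim_h W \ge k+g$.

We claim that $\dim_h W_0=0$. If not, take a curve in $W_0$ through $h$, and let $T$ be
its smooth projective model. The rational map $C \times T \dashrightarrow M$ is constant
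on $\{b_1\} \times T$, but not on the general $\{c\} \times T$. By the rigidity lemma, it
is not a morphism. So by equation~\eqref{equation:Degrees}, its restriction to some
$C \times \{t_0\}$ is a map $h''$ of degree less than $e_m$. By lemma~\ref{lemma:Limit},
$h''$ is integral. For general $c$, the curve $\{c\} \times T$ maps into the fiber of
$\pi$ through $h(c)$, as that fiber is closed in $M$. So $h''$ meets $M^0$ and
$\psi \circ h''=\psi \circ h$. This contradicts the choice of $h$.

Proposition~\ref{proposition:Break} now gives a union $\Gamma$ of degree less than
$j(n+2)$. Every $H$-degree is a multiple of $j$, so the components of $\Gamma$ have degree
at most $e$. This contradicts lemma~\ref{lemma:Trap}. So $Y$ is a point, and we have the
required chains.

A smooth complex projective variety which is rationally chain connected is rationally
connected \cite[IV.3.10]{Kollar}. By Nagano's theorem \cite{Nagano}, $M$ is partitioned
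into immersed submanifolds whose tangent spaces are spanned by the sections of $\cV$ and
their iterated brackets. A curve tangent to $\cV$ stays in one of them. So there is only
one, and $\cV$ is bracket generating everywhere.
\end{proof}

\subsection{Ampleness along a curve}
We first move the curve into general position.

\begin{lemma}\label{lemma:Move}
Assume the hypotheses of theorem~\ref{theorem:Chains}, and fix $b \in C$. There is an
integer $e_1$ so that, for general $x \in M$, there is a map
$h \colon C \to M \setminus Z$ with $h(b)=x$, $H \cdot h=e_1$ and $h^*\cV(-b)$ globally
generated.
\end{lemma}
\begin{proof}
On $M \setminus Z$, let $\cV_j$ be the subsheaf of $TM$ generated by brackets of at most
$j$ sections of $\cV$. The sheaf $\cV_j/\cV_{j-1}$ is a quotient of $\cV^{\otimes j}$. Let
$G$ be a quotient bundle of $f^*TM$ of least slope; it is semistable. By hypothesis (3),
there is a least $j$ for which $f^*\cV_j \to G$ is not zero. We get a nonzero map from the
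ample bundle $(f^*\cV)^{\otimes j}$ to $G$. So $G$ has positive slope, and $f^*TM$ is ample
by Hartshorne's criterion \cite{Hartshorne}.

Choose $u>0$ so that $\Sym^u(f^*\cV)(-b)$ and $\Sym^u(f^*TM)(-b)$ are globally generated,
and pass to a reduction in which this still holds. Any line bundle which receives a nonzero
map from $f_m^*\cV$ or from $f_m^*TM$ has degree at least $q^m/u$. Take $q^m/u>2g$. By Serre
duality,
\[
H^1\left(f_m^*TM(-b)\right)=0, \qquad
H^1\left(f_m^*\cV(-b-c)\right)=0 \text{ for all } c \in C.
\]
These are open conditions in the scheme $\Hom(C,M \setminus Z)$ over $\Lambda$. By the
first, evaluation at $b$ is a smooth morphism from a neighborhood of $f_m$ to the model of
$M$ over $\Lambda$ \cite[II.1.7]{Kollar}. Its image is open, so contains the general complex
point of $M$. The second condition gives global generation. Let $e_1=H \cdot f_m$.
\end{proof}

We now prove theorem~\ref{theorem:Chains}.
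\begin{proof}
Take $e_1$ from lemma~\ref{lemma:Move}, and let $e=(n+3)e_1$. Suppose that $\dim Y>0$. The
system is bracket generating on a dense open set, so $d\psi$ does not vanish on $\cV_x$ at a
general point $x \in M^0$. By lemma~\ref{lemma:Move}, we can assume that $f(b)=x$, that
$H \cdot f=e_1$ and that $f^*\cV(-b)$ is globally generated. Let
$d=\deg f^*\cV=-\kappa_{\cI} \cdot f$. Pass to a reduction in which all of this remains true,
with
\[
p>e, \qquad \frac{2ase_1}{p}<\frac{1}{n+2}.
\]
Let $h=f_m$ and $k=\lfloor q^m/(n+2) \rfloor$, and choose $k$ points $b_i$ with
$h(b_i) \in M^0$. Below, $O(1)$ denotes a quantity bounded independently of $m$. By
corollary~\ref{corollary:Dimension},
\[
\dim_h W \ge q^m\left(d-\frac{ase_1}{p}\right)-nk+O(1).
\]

We bound $\dim_h W_0$ by the dimension of the tangent space of the reduced set $W_0$. A
tangent vector is a section $\sigma$ of $h^*TM$ with $\delta\sigma=0$ and $d\psi(\sigma)=0$.
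Since $dh=0$, the equation $\delta\sigma=0$ says that $d(\alpha(\sigma))=0$ for every local
section $\alpha$ of $\cI$. So if $\vartheta(\sigma) \ne 0$, its order of vanishing at $b$ is
a multiple of $p$. As in lemma~\ref{lemma:Abnormal}, the sections $\vartheta(\sigma)$ form a
space of dimension at most $s(1+ae_1q^m/p)$.

If $\vartheta(\sigma)=0$, then $\sigma$ is a section of $h^*\cV$. Any line bundle which
receives a nonzero map from $h^*\cV$ has degree at least $q^m$. So
$H^1(h^*\cV(-B))=0$ for every divisor $B$ of degree at most $q^m-2g$. Therefore
$H^0(h^*\cV)$ has dimension $q^m d+r(1-g)$, and its elements take arbitrary values at any
$q^m-2g$ points. Choose points at which $d\psi$ is not zero on $h^*\cV$. We see that the
equation $d\psi(\sigma)=0$ has codimension at least $q^m-2g$ in $H^0(h^*\cV)$. Altogether,
\[
\dim_h W_0 \le q^m\left(d-1+\frac{ase_1}{p}\right)+O(1).
\]

Subtracting,
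\[
\dim_h W-\dim_h W_0-k \ge q^m\left(\frac{1}{n+2}-\frac{2ase_1}{p}\right)+O(1).
\]
For large $m$, this exceeds $g$, and $(H \cdot h)/k \le e<p$. So
proposition~\ref{proposition:Break} applies, and contradicts lemma~\ref{lemma:Trap}. Hence
$Y$ is a point.
\end{proof}

\section{Example: semicanonical systems}

The rigidity theorems of \cite{McKay} concern systems for which $\det \cI$ is proportional
to $\kappa_M$.

\begin{theorem}[Demailly \cite{Demailly:2002}]\label{theorem:Demailly}
A nonsingular Pfaffian system $\cI$ on $M$ with $\det \cI$ pseudoeffective is integrable.
\end{theorem}

\begin{corollary}\label{corollary:Semicanonical}
Suppose that $\cI$ is nonsingular and not integrable, and that
$c_1(\cI)=t \, c_1(\kappa_M)$ in real cohomology, with $0<t<1$. Then every point of $M$ lies
on a rational integral curve. Every extremal ray on which $\kappa_M$ is negative is spanned
by a rational integral curve.
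\end{corollary}
\begin{proof}
Numerically, $\kappa_{\cI}$ is a positive multiple of $\det \cI$ and of $\kappa_M$. By
theorem~\ref{theorem:Demailly}, it is not pseudoeffective. Apply theorem~\ref{theorem:Psef},
corollary~\ref{corollary:Closed} and theorem~\ref{theorem:Cone}.
\end{proof}

\begin{example}
The bracket of a nonsingular system is a section of $\Lambda^2\cV^* \otimes \cI^*$. Suppose
that some homogeneous polynomial of degree $m>0$, invariant under
$\operatorname{SL}_r \times \operatorname{SL}_s$, is nowhere zero on this section. Contact
structures (the Pfaffian) and quaternionic contact structures (the discriminant) are special
cases. The polynomial trivializes $(\det \cV^*)^{2m/r} \otimes (\det \cI^*)^{m/s}$. So
corollary~\ref{corollary:Semicanonical} applies, with $t=2s/(r+2s)$. No Cartan geometry is
needed, and $r$ and $s$ are arbitrary.
\end{example}

\section{Example: Cartan geometries}

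\begin{corollary}
Suppose that some subbundle of $TM$ has ample determinant. If $M$ bears a holomorphic Cartan
geometry, with any model $G/H$, then $M=G/H$ is a generalized flag variety and the geometry
is the model geometry.
\end{corollary}
\begin{proof}
By theorem~\ref{theorem:Fano}, $M$ is rationally connected. Biswas and McKay
\cite{BiswasMcKay} prove that the geometry is lifted from a manifold $M'$ without rational
curves, along a bundle $M \to M'$ whose fibers are generalized flag varieties. So $M'$ is a
point.
\end{proof}

The subbundle need not be related to the geometry, and $H$ need not be maximal.

\section{Example: hyperbolic directed manifolds}

Following Demailly \cite{Demailly:1997}, a subbundle $\cV \subset TM$ is \emph{hyperbolic}
if no nonconstant entire curve is tangent to it. Theorem~\ref{theorem:Main} gives the
following at once.

\begin{corollary}
If $\cV$ is hyperbolic, or merely has no rational integral curves, then $\det \cV^*$ is nef.
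\end{corollary}

\begin{example}
The inequality $\kappa_{\cI} \cdot f<0$ in theorem~\ref{theorem:Main} cannot be relaxed, even
on $\PP^n$. Take $n \ge 2$ and complex numbers $\lambda_0,\dots,\lambda_n$ whose only rational
linear relation, up to scale, is $\sum \lambda_i=0$. The form
$z_0 \cdots z_n \sum \lambda_i \, dz_i/z_i$ defines a system with $\cI=\cO(-n-1)$, so
$\kappa_{\cI}$ is trivial. Take an integral map which meets the torus
$z_0 \cdots z_n \ne 0$. All residues of $\sum \lambda_i \, dz_i/z_i$ vanish on it. So every
$z_i/z_0$ has neither zeros nor poles, and the map is constant.
\end{example}

\section{Conclusion}

The canonical bundle of a Pfaffian system governs its rational integral curves much as the
canonical bundle of a variety governs its rational curves. Integrability plays no part in
their existence, and its failure only shortens the extremal rays.

We have not proved that our chains can be replaced by irreducible curves, and in
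theorem~\ref{theorem:Chains} a chain might run through the singular locus. The usual smoothing
of chains does not carry over: if a chain is smoothed to an integral curve, each form in
$\cI$ must have zero period around each vanishing cycle, and this imposes conditions at the
nodes.

\begin{conjecture}
Under the hypotheses of theorem~\ref{theorem:Fano}, two general points of $M$ lie on an
irreducible rational curve tangent to $\cV$.
\end{conjecture}

All of our existence proofs pass through positive characteristic. We do not know whether
theorem~\ref{theorem:Psef} holds on compact K\"ahler manifolds.

\end{document}
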